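\documentclass[12pt, onecolumn]{IEEEtran}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\mc}{\mathcal}
\newcommand{\mbb}{\mathbb}
\newcommand{\Lock}{\mathrm{Lock}}
\newcommand{\Narrow}{\mathrm{Narrow}}
\newcommand{\Wide}{\mathrm{Wide}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ass}[lem]{Assumption}
\newtheorem{ex}[lem]{Example}

\title{Semantic Security against Arbitrary and Quantum Eavesdroppers via Learning with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wiretap codes are constructed whose semantic security against efficient eavesdroppers rests on the learning with errors (LWE) assumption and requires no model of the eavesdropper's channel. One security component, which depends only on the main channel, is combined with any error-correcting code without loss of rate. It is secure against every eavesdropper who cannot reproduce the statistics of the main channel on a short random prefix of the codeword. Her observation of this prefix is otherwise arbitrary, and she may see the rest of the codeword without noise. The construction also gives a fuzzy extractor which corrects a constant fraction of errors and is secure for all sources with polynomial fuzzy min-entropy at a slightly larger radius. For quantum wiretap channels whose main channel has a distillable Choi state, secure communication is shown to be possible, at the full classical capacity, exactly when the main channel is not a degraded version of the eavesdropper's. This covers every qubit channel which is not antidegradable. Earlier constructions needed idealized obfuscation, or else indistinguishability obfuscation and memoryless binary-input channels.
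\end{abstract}

\section{Introduction}

\subsection{Semantic security}

A wiretap channel consists of a channel $T$ to the intended receiver and a channel $U$ to an eavesdropper \cite{Wyner}. A code is semantically secure if the eavesdropper cannot tell the encodings of any two messages apart \cite{GM,BTV}. Wiese and Boche \cite{WB} showed that this can be achieved, up to the secrecy capacity, by placing a security component in front of an ordinary error-correcting code.

Such codes have two limitations. First, the designer must know a bound on the information which reaches the eavesdropper. Second, no secure code exists if $U$ is less noisy than $T$ \cite{CK}. Both limitations concern eavesdroppers with unlimited computing power. The original definition of semantic security \cite{GM} considers efficient eavesdroppers only. For them, the evident obstacle is much smaller: a code is insecure if the eavesdropper can produce something which looks like the receiver's observation, because she can then run the decoder. This paper shows that, under a standard lattice assumption, security is possible whenever she is far from being able to do so.

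\subsection{Codes based on obfuscation}

We call $T$ a \textit{degraded version} of $U$ if it arises by passing the output of $U$ through a further channel. Ishai, Korb, Lou and Sahai \cite{IKLS} showed that every discrete memoryless pair where this is not the case admits a computationally secure code, assuming virtual black-box obfuscation of certain evasive functions. Their sender transmits a random string, followed by an obfuscated program which releases the secret on any typical noisy version of that string. We keep this architecture. Ishai, Jain, Lou, Sahai and Zhandry \cite{IJLSZ} replaced the idealized assumption by indistinguishability obfuscation and injective pseudorandom generators, for memoryless channels with binary input.

\subsection{Fuzzy extractors}

The source version of the problem is to derive a key from a string which can only be read with errors \cite{DORS}. Fuller, Reyzin and Smith \cite{FRS} identified the necessary condition, called \textit{fuzzy min-entropy}: no Hamming ball of the tolerated radius may have noticeable probability. They proved that no information-theoretic construction serves all such sources. Virtual grey-box obfuscation does \cite{BCKP}. Other computational constructions restrict the source and correct a sublinear number of errors \cite{CFPRS}, or rest on new distributional assumptions \cite{GZ}.

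\subsection{Contributions}

Our only hardness assumption is LWE with a subexponential modulus.

\paragraph{Arbitrary eavesdroppers}
Theorem \ref{thm:arbitrary} gives, for a discrete main channel and any rate below its Shannon capacity, one polynomial-time code which is secure against all eavesdroppers who cannot imitate that channel. Their channels may have arbitrary memory and need not have a short description. Among memoryless eavesdroppers, the code is secure against every one against whom any efficient code is secure.

\paragraph{Fuzzy extractors for all sources}
Corollary \ref{cor:fuzzy} gives one fuzzy extractor for all sources of length $\nu$ with fuzzy min-entropy $\nu^\alpha$, with an arbitrarily small constant slack in the relative radius. To our knowledge, no such construction from a standard assumption has been published.

\paragraph{Quantum wiretap channels}
Theorem \ref{thm:quantum} treats eavesdroppers who hold quantum channel outputs. If the main channel has classical output or a distillable Choi state, then the computational secrecy capacity is zero in the degraded case and equals the classical capacity otherwise.

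\paragraph{Method}
The proofs have three parts.
\begin{enumerate}
\item We hide a bit behind a conjunction of set-membership conditions. This \textit{lock} is secure if the sets could have been exchanged for disjoint \textit{decoy} sets without the eavesdropper noticing. The decoys depend on her observation, but the lock is made without knowing them.
\item We express any score function by random half-lines. An explicit pairing of half-lines produces decoys as soon as the eavesdropper's best score is below the receiver's. The pairing also works for density matrices.
\item We show that random samples from any source which is hard to approximate are, up to negligible error, a mixture of distributions with decoys.
\end{enumerate}

\subsection{Related techniques}

The lock is a graph-induced encoding of Gentry, Gorbunov and Halevi \cite{GGH}. Such encodings were used for conjunctions in \cite{BVWW} and for compute-and-compare programs by Wichs and Zirdelis \cite{WZ} and Goyal, Koppula and Waters \cite{GKW}. From the latter two papers we take the idea of stretching a hidden string inside a branching program and hashing it at the last layer. Removing only part of the states of an encoded program is due to Chen, Vaikuntanathan and Wee \cite{CVW}. In our proof, the whole branching program exists only in the analysis. We also use the key-dependent encryption of \cite{ACPS}. The third part above builds on the pinning argument of \cite{Montanari,RT}. The role of distillability in Theorem \ref{thm:quantum} parallels its role for tensor-stable positive maps in \cite{MRW}.

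\subsection{Overview}

Section \ref{sect:prelims} fixes notation and the assumption. Sections \ref{sect:locks} and \ref{sect:seals} present the security component, and Section \ref{sect:asymptotics} states the coding theorems. The longer proofs are in Sections \ref{sect:lockproof}--\ref{sect:codingproofs}. Section \ref{sect:conclusion} discusses limitations. The appendix proves two known lemmas in the form needed here.

\section{Preliminaries}\label{sect:prelims}

\subsection{Basic definitions and notation}

Logarithms have base 2, and $[k]=\{1,\ldots,k\}$. Mutual information is written $I(X\wedge Y)$. The distance of two distributions is $\lVert P-Q\rVert=\frac12\lVert P-Q\rVert_1$. Algorithms may draw uniformly from any finite range of integers.

A function of the security parameter $\lambda$ is \textit{negligible} if it decays faster than every inverse polynomial. Consider two random variables which depend on $\lambda$ and on further data. They are \textit{indistinguishable}, written $\approx$, if for every polynomial $p$ the distinguishing advantage, maximized over the data and over all circuits of size $p(\lambda)$, is negligible. Thus fixed data can be wired into reductions, and polynomially many steps can be chained. For quantum channels, ``circuit'' means a quantum circuit with arbitrary gates on boundedly many qubits. Our reductions run the distinguisher once, so they apply to both kinds of circuits.

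We use two statistical facts.
\begin{itemize}
\item \textit{Leftover hashing} \cite{HILL}: if $f$ is drawn from a universal family with range $\mc G$, and $b$ is independently uniform on a set of size at least $2^{2\lambda}\lvert\mc G\rvert$, then $(f,f(b))$ is within $2^{-\lambda}$ of $(f,\text{uniform})$. Multiplication by a uniform matrix over $\mbb Z_q$ is universal on binary vectors.
\item \textit{Flooding}: the uniform distribution on an interval of at least $2^{\lambda-3}$ integers changes negligibly under a shift of size polynomial in $\lambda$.
\end{itemize}

\subsection{Learning with errors}

\begin{ass}[LWE]\label{ass:lwe}
There are an integer $c\geq1$ and efficiently samplable distributions $\chi_\kappa$ on the integers in $[-\kappa^c,\kappa^c]$ with the following property. Let $A$ be a uniform matrix over $\mbb Z_{2^\kappa}$ with $\kappa^c$ columns and polynomially many rows. Let $s$ and $u$ be uniform vectors, and let $e$ have independent entries from $\chi_\kappa$. Then $(A,As+e)\approx(A,u)$ with security parameter $\kappa$.
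\end{ass}

For truncated Gaussian noise, this follows from the quantum worst-case hardness of approximating standard lattice problems in dimension $d$ within a factor $2^{d^\epsilon}$ for some $\epsilon>0$ \cite{Regev,PRS}. Assumption \ref{ass:lwe} is in force throughout, and we set
\[
L=12\lambda^{c+1}.
\]

\begin{lem}[cf.\ \cite{BLMR,GKPV}]\label{lem:lwe}
Let all unspecified dimensions be polynomial in $\lambda$.
\begin{enumerate}
\item Let $\kappa\geq\lambda$ be polynomial in $\lambda$. Let $S$ be a uniform binary matrix with $\kappa^{c+1}$ columns, $B$ a uniform matrix over $\mbb Z_{2^\kappa}$, and $E$ a matrix of $\chi_\kappa$-noise. Then $(S,SB+E)\approx(S,\mathrm{uniform})$.
\item Let $Q=2^\lambda$, and let $b$ be uniform on a subset of $\{0,1\}^L$ of size at least $2^{L/4}$. Let $A$ be uniform over $\mbb Z_Q$, and let the entries of $e$ be uniform integers in $[-Q/16,Q/16)$. Then $(A,Ab+e)\approx(A,\mathrm{uniform})$.
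\end{enumerate}
\end{lem}

\begin{proof}
See the appendix.
\end{proof}

For square $A$, the map $(A,b,e)\mapsto(A,Ab+e)$ in part 2) lengthens its input. Hence pseudorandom generators of any polynomial stretch exist \cite[Section 3.3]{Goldreich}.

\subsection{Wiretap codes}

A \textit{code} is a sequence of polynomial-time randomized encoders and decoders, indexed by the blocklength, whose maximal error probability over the memoryless channel $T$ tends to zero. Over a discrete channel, codes exist at every rate below the capacity $C(T)$ \cite{Forney}. A code is \textit{semantically secure} if the eavesdropper's views for any two messages are indistinguishable, with the blocklength as security parameter. The \textit{computational secrecy capacity} is the supremum of the rates of such codes. It is at most $C(T)$. If $T$ is a degraded version of $U$, then not even one bit can be sent securely, since the eavesdropper can simulate $T$ and decode.

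\section{Locks}\label{sect:locks}

A lock is made from subsets $A_1,\ldots,A_L$ of an alphabet $\Sigma$ and a bit $\mu$. It opens for anyone who names an element of every set.

\begin{thm}\label{thm:lock}
There are algorithms for making and opening $\Lock(A_1,\ldots,A_L;\mu)$, running in time polynomial in $\lambda$ and $\lvert\Sigma\rvert$, and a constant $\lambda_0$ depending only on $c$, such that the following holds.
\begin{enumerate}
\item If $\lambda\geq\lambda_0$ and $a_k\in A_k$ for all $k$, then opening the lock with $(a_1,\ldots,a_L)$ yields $\mu$ with probability at least $7/8$.
\item Let $\lvert\Sigma\rvert$ be polynomial in $\lambda$. For each $k$, let $A_k^0$ and $A_k^1$ be disjoint subsets of $\Sigma$. Let $b$ be uniform on a subset of $\{0,1\}^L$ of size at least $2^{L/4}$. Then $\Lock(A_1^{b_1},\ldots,A_L^{b_L};\mu)$ is indistinguishable from a \emph{dummy lock}, whose distribution is efficiently samplable and depends only on $\lambda$ and $\lvert\Sigma\rvert$.
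\end{enumerate}
\end{thm}

\begin{proof}
See Section \ref{sect:lockproof}.
\end{proof}

The decoys $A_k^{1-b_k}$ are not an input of the algorithm. If $b_k$ is constant, the decoy can be taken empty, so disjointness matters only at the coordinates where $b$ varies.

\section{Tests and Seals}\label{sect:seals}

\subsection{Tests and half-lines}

Let $\mc X$ be a finite set and $\mc Y=[r]$ with $r\geq2$.

\begin{defn}
A \textit{test} $\tau=(s,\theta,\gamma,\delta)$ consists of a score function $s:\mc X\times\mc Y\to[0,1]$, a threshold $\theta$, a margin $\gamma>0$ and a number $0<\delta\leq1/(2r+2)$, all rational. For strings $x,y$ of equal length, $s(x,y)$ denotes the average score per letter.
\end{defn}

For $0\leq j\leq r$, define the \textit{half-lines} $I_j^-=\{y\in\mc Y:y\leq j\}$ and $I_j^+=\{y\in\mc Y:y>j\}$. We treat them as $2r+2$ distinct objects, although some coincide as sets. Put $s(x,0)=s(x,r+1)=0$, and define a channel $J$ from $\mc X$ to the half-lines by
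\[
J(I_j^\mp\vert x)=\frac1{2r+2}\pm\frac\delta2\bigl(s(x,j)-s(x,j+1)\bigr).
\]
Any two values of $J$ differ by a factor of at most 3. A letter $y$ lies in $I_j^-$ for $j\geq y$ and in $I_j^+$ for $j<y$. The resulting sums telescope, so that
\begin{equation}\label{eq:hit}
\sum_{I\ni y}J(I\vert x)=\frac12+\delta s(x,y).
\end{equation}

The next lemma is the source of all decoys. For classical eavesdroppers we need it only for $1\times1$ matrices. In that case $(\rho_x)$ is a posterior distribution, and $\Lambda=\max_y\sigma_y$ always satisfies the hypothesis.

\begin{lem}\label{lem:pairing}
Let $(\rho_x)_{x\in\mc X}$ be positive semidefinite matrices whose sum $\bar\rho$ has trace 1, and put $\sigma_y=\sum_xs(x,y)\rho_x$. Assume that
\[
\sigma_y\leq\Lambda\leq\frac{\bar\rho}{\delta(2r+2)}\qquad\text{for all }y\in\mc Y.
\]
Then there are positive semidefinite matrices $\rho(I,I')=\rho(I',I)$ with
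\[
\sum_{I'}\rho(I,I')=\sum_xJ(I\vert x)\rho_x,\qquad
\sum_{I\cap I'\neq\varnothing}\tr\rho(I,I')=2\delta\tr\Lambda.
\]
\end{lem}

\begin{proof}
With $\sigma_0=\sigma_{r+1}=0$, the matrices
\[
\Gamma_j=\delta(\Lambda-\sigma_j),\qquad
\Pi_j=\frac{\bar\rho}{2r+2}-\delta\Lambda+\frac\delta2(\sigma_j+\sigma_{j+1})
\]
are positive semidefinite. Assign $\Pi_j$ to the pair $(I_j^-,I_j^+)$ and to its reverse, for $0\leq j\leq r$. Assign $\Gamma_j$ to $(I_{j-1}^-,I_j^+)$ and to its reverse, for $1\leq j\leq r$. All these pairs are disjoint. Assign $\Gamma_0=\delta\Lambda$ to $(I_0^+,I_0^+)$, assign $\Gamma_{r+1}=\delta\Lambda$ to $(I_r^-,I_r^-)$, and assign zero to the remaining pairs. The marginal at $I_j^-$ is $\Pi_j+\Gamma_{j+1}$ and that at $I_j^+$ is $\Pi_j+\Gamma_j$. These equal $\bar\rho/(2r+2)\pm\delta(\sigma_j-\sigma_{j+1})/2$, as required.
\end{proof}

Now set
\[
t=\lceil\log(8L)\rceil\,\lceil(\delta\gamma)^{-2}\rceil,\qquad N=Lt,\qquad\Sigma=\mc Y^t.
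\]
For a fixed test, $\lvert\Sigma\rvert$ is polynomial in $\lambda$. Cut a sequence of $N$ half-lines into $L$ blocks of length $t$. The \textit{acceptance set} of a block $(I_1,\ldots,I_t)$ consists of all $a\in\Sigma$ with $a_u\in I_u$ for at least $(\frac12+\delta\theta)t$ indices $u$.

\begin{lem}\label{lem:blocks}
\begin{enumerate}
\item If the events $y_u\in I_u$, $u\in[N]$, are independent and each has probability at least $\frac12+\delta(\theta+\gamma)$, then all $L$ blocks of $y$ are accepted with probability at least $7/8$.
\item Let $(I_u^0,I_u^1)$, $u\in[N]$, be independent pairs, each of which intersects with probability at most $2\delta(\theta-\gamma/2)$. Let $A_k^0,A_k^1$ be the acceptance sets of the two sequences. Except with probability $2^{-L}$, the sets $A_k^0$ and $A_k^1$ are disjoint for at least $L/2$ indices $k$.
\end{enumerate}
\end{lem}

\begin{proof}
By Hoeffding's inequality, a block in 1) is rejected with probability at most $e^{-2\delta^2\gamma^2t}\leq1/(8L)$. In 2), a common element of $A_k^0$ and $A_k^1$ has at least $(1+2\delta\theta)t$ hits in total. This forces at least $2\delta\theta t$ pairs of the block to intersect, which again has probability at most $1/(8L)$. It happens for more than $L/2$ blocks with probability at most $2^L(8L)^{-L/2}\leq2^{-L}$.
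\end{proof}

\subsection{Security by seals}

The \textit{seal} of a bit $\mu$ under $x\in\mc X^\nu$ is made as follows. Draw independent uniform positions $i_1,\ldots,i_N\in[\nu]$ and half-lines $I_u$ from $J(\cdot\vert x_{i_u})$. Output the positions and $\Lock(A_1,\ldots,A_L;\mu)$, where the $A_k$ are the acceptance sets. A holder of $y\in\mc Y^\nu$ opens the lock with $(y_{i_1},\ldots,y_{i_N})$. A \textit{dummy seal} consists of uniform positions and an independent dummy lock.

For a random string $X$ and side information $Z$ with values in any finite set, define
\[
G_\tau(X\vert Z)=\max_g\mbb P\bigl[s(X,g(Z))\geq\theta-\gamma\bigr],
\]
where $g$ ranges over all functions into $\mc Y^\nu$. Indistinguishability \textit{given $Z$} means that the distinguishing circuit may depend on $Z$ in any way.

\begin{thm}\label{thm:seal}
Fix a test $\tau$ and let $\lambda\geq\lambda_0$.
\begin{enumerate}
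\item If $s(x,y)\geq\theta+\gamma$, then opening the seal with $y$ yields $\mu$ with probability at least $3/4$.
\item If $\nu\leq2^\lambda$ and $G_\tau(X\vert Z)\leq2^{-2L^3}$, then the seal under $X$ is indistinguishable from a dummy seal given $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Part 1) follows from \eqref{eq:hit}, Lemma \ref{lem:blocks} and Theorem \ref{thm:lock}. For part 2), see Section \ref{sect:sealproof}.
\end{proof}

Define the \textit{cost} of a seal as $(\lambda r^t\lvert\tau\rvert\lceil\log\nu\rceil)^C$, where $\lvert\tau\rvert$ is the bit length of the test. We take the constant $C$, depending only on $c$ and the alphabets, so large that the cost bounds the length of the seal, the time to make and open it with random access to $x$ and $y$, and the numbers $2L^3$, $N\log\lvert\mc X\rvert$ and $\gamma^{-2}$.

To \textit{seal a key} $K\in\{0,1\}^\eta$, take the largest $\lambda\geq\lambda_0$ with cost at most $\eta$, and seal every bit of $K$ independently $\eta$ times. If $s(x,y)\geq\theta+\gamma$, majority decisions recover $K$ except with probability $\eta e^{-\eta/8}$. We always take for $\eta$ a fixed positive power of $\nu$, rounded down. For a fixed test, $\lambda$ and $\nu$ are then polynomially related.

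\begin{cor}\label{cor:key}
Fix a test $\tau$. If $G_\tau(X\vert Z)\leq2^{-2\eta^3}$, then for every $K$ the sealed key is indistinguishable from $\eta^2$ dummy seals given $Z$.
\end{cor}

\begin{proof}
Replace the seals one at a time. In each step, add to $Z$ the random choices of the other seals and the letters of $X$ which they read. The choices are independent of $(X,Z)$, and the letters take at most $2^{\eta^3}$ values. By the union bound, $G_\tau$ grows to at most $2^{-\eta^3}\leq2^{-2L^3}$. Now apply Theorem \ref{thm:seal}.
\end{proof}

\subsection{Fuzzy extractors}

\begin{cor}\label{cor:fuzzy}
Fix $\mc X$ and rational numbers $p,\epsilon,\alpha\in(0,1)$. There are polynomial-time algorithms which turn $x\in\mc X^\nu$ into a uniform key of $\lfloor\nu^{\alpha/4}\rfloor$ bits and a public string, such that the following holds.
\begin{enumerate}
\item For all $x,y$ at Hamming distance at most $p\nu$, the key is recovered from $y$ and the public string except with negligible probability.
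\item Suppose that no function of $Z$ lies within distance $(p+\epsilon)\nu$ of $X$ with probability above $2^{-\nu^\alpha}$. Then, given $Z$ and the key, the public string is indistinguishable from an independent string with a fixed distribution.
\end{enumerate}
\end{cor}

\begin{proof}
Seal a uniform key with $\eta=\lfloor\nu^{\alpha/4}\rfloor$, using $s(x,y)=1_{\{x=y\}}$, $\gamma=\epsilon/2$ and $\theta=1-p-\gamma$. Apply Corollary \ref{cor:key}.
\end{proof}

If the fuzzy min-entropy at radius $p\nu$ is at least a fixed multiple of $\nu$, no slack is needed. Indeed, a ball of radius $(p+\epsilon)\nu$ is covered by $2^{\epsilon'\nu}$ balls of radius $p\nu$, where $\epsilon'\to0$ as $\epsilon\to0$.

\section{Asymptotic Consequences}\label{sect:asymptotics}

\subsection{Arbitrary eavesdroppers}

Let $T:\mc X\to\mc Y$ be a discrete channel, and let $P_T$ be the joint distribution of a uniform input and its output. Our codewords have length $\nu+n$ with $\nu=\lceil\sqrt n\rceil$. They begin with a \textit{probe} $X$, which is uniform on $\mc X^\nu$. The eavesdropper observes the output $Z$ of an arbitrary channel with input $X$ and any finite output alphabet. She also receives the other $n$ letters without noise. Her circuit may depend on $Z$ in any way.

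\begin{defn}
Fix a rational $\alpha\in(0,1)$. The eavesdropper \textit{cannot imitate $T$} if there is an $\epsilon_0>0$ such that, for all large $\nu$ and every function $g$ into $\mc Y^\nu$, the joint type of $(X,g(Z))$ is within $\epsilon_0$ of $P_T$ with probability at most $2^{-\nu^\alpha}$.
\end{defn}

\begin{thm}\label{thm:arbitrary}
Let $T$ have rational entries. There is a polynomial-time security component, depending only on $T$ and $\alpha$, which turns every code for $T$ into a code of the same asymptotic rate that is semantically secure against every eavesdropper who cannot imitate $T$. In particular, every rate below $C(T)$ is achieved.
\end{thm}

\begin{proof}
See Section \ref{sect:codingproofs}. Rationality is used only to compute thresholds.
\end{proof}

\begin{cor}\label{cor:memoryless}
This code is secure against all discrete memoryless channels $U$ of which $T$ is not a degraded version.
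\end{cor}

\begin{proof}
The degraded versions of $U$ form a compact convex set. Separating $T$ from it gives a score function with values in $[0,1]$ and an $\epsilon>0$ such that
\[
\mbb E_{P_T}s=v+4\epsilon,\qquad v=\mbb E\max_y\mbb E[s(X_1,y)\vert Z_1].
\]
Given $Z$, the letters of $X$ are independent. Apply Hoeffding's inequality first given $Z$ and then to $Z$. For every $g$, this gives $s(X,g(Z))\leq v+2\epsilon$ except with probability $2e^{-2\epsilon^2\nu}$. Thus the eavesdropper cannot imitate $T$.
\end{proof}

\begin{ex}
Let $T$ be binary symmetric with crossover probability $0.1$. The code is secure against everyone who cannot guess the probe with at most $11\%$ errors, except with probability $2^{-\nu^\alpha}$. This includes the erasure channel with erasure probability $0.3$. For that pair, the information-theoretic secrecy capacity is zero, whereas Theorem \ref{thm:arbitrary} gives every rate below $C(T)\approx0.53$.
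\end{ex}

\subsection{Quantum wiretap channels}

Let $T$ and $U$ be finite-dimensional memoryless quantum channels with a common input. Codes may now use fixed state preparations and measurements on blocks of bounded size, and $C(T)$ is the classical capacity. The \textit{Choi state} of $T$ is obtained by sending half of a maximally entangled state through $T$. It is \textit{distillable} if local operations and classical communication can turn sufficiently many copies into a maximally entangled state with arbitrarily high fidelity.

We say that $U$ \textit{mimics} $T$ if, for every $k$ and every measurement of the output of $T^{\otimes k}$, some measurement of the output of $U^{\otimes k}$ has the same outcome distribution for all input states.

\begin{thm}\label{thm:quantum}
Let Assumption \ref{ass:lwe} hold for quantum circuits.
\begin{enumerate}
\item If $U$ does not mimic $T$, the computational secrecy capacity equals $C(T)$.
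\item Let $T$ have classical output or a distillable Choi state. Then the computational secrecy capacity is $0$ if $T$ is a degraded version of $U$, and it is $C(T)$ otherwise.
\end{enumerate}
\end{thm}

\begin{proof}
See Section \ref{sect:codingproofs}.
\end{proof}

The strongest eavesdropper holds the whole environment of $T$, so that $U$ is the complementary channel. If $T$ is a degraded version of this $U$, it is called \textit{antidegradable}.

\begin{cor}
Every qubit-to-qubit channel which is not antidegradable has computational secrecy capacity $C(T)$ against its environment.
\end{cor}

\begin{proof}
Channels with a separable Choi state are of measure-and-prepare form and hence antidegradable. Every entangled two-qubit state is distillable \cite{HHH}.
\end{proof}

For the depolarizing channel $\rho\mapsto(1-p)\rho+p\,\mathrm{id}/2$, this covers the whole range $p<1/3$ below the cloning threshold \cite{Bruss}.

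\section{Proof of Theorem \ref{thm:lock}}\label{sect:lockproof}

We first define the lock. We then show that it cannot be told from an encoding of any reversible program with input $b$. Finally, we choose a program whose encoding does not depend on the secret.

\subsection{Construction and correctness}

The lock has $h=2L$ layers. Layer $j$ reads coordinate $k(j)$, where $k(j)=j$ for $j\leq L$ and $k(j)=j-L$ otherwise. Set
\begin{gather*}
\kappa=4\lambda h,\qquad q=2^\kappa,\qquad w=\kappa^{c+1},\qquad\ell=w\kappa+2\lambda,\qquad P=16L,\\
W=2L\ell P+2h+1,\qquad m=2Ww\kappa+2\lambda,\qquad\Delta=m^22^\lambda,\qquad\Theta=2^{2\lambda h}.
\end{gather*}
Apart from $q$, $\Delta$ and $\Theta$, these numbers are polynomial in $\lambda$. Choose $\lambda_0$ so that $2\Delta m\leq2^{2\lambda}$, $w,h<2^\lambda$ and $hw2^{-w}\leq1/8$ for $\lambda\geq\lambda_0$.

An integer matrix is \textit{short} if its entries lie in $[-\Delta,\Delta]$. For a matrix $B$ over $\mbb Z_q$ with $m$ columns, $B^{-1}(u)$ denotes a uniformly random short solution $d$ of $Bd=u$, or zero if there is none. Matrices on the right-hand side are treated column by column.

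\begin{lem}[cf.\ \cite{MP,LW}]\label{lem:trapdoor}
Let $R\leq Ww$.
\begin{enumerate}
\item One can efficiently generate $B\in\mbb Z_q^{R\times m}$, within $m2^{-\lambda}$ of uniform, together with a trapdoor. For every $u$, the trapdoor allows one to sample a solution of $Bd=u$, with entries at most $2\Delta$ in absolute value, whose distribution is within $2^{-\lambda}$ of $B^{-1}(u)$.
\item All but a fraction $m2^{-\lambda}$ of the matrices $B$ have the following property. Split the rows into groups $B'$ and $B''$. If $u'$ is fixed and $u''$ is uniform, then $B^{-1}(u',u'')$ is within $2^{-\lambda}$ of $(B')^{-1}(u')$. If the first group is empty, the latter is a uniform short vector.
\end{enumerate}
\end{lem}

\begin{proof}
See the appendix.
\end{proof}

For sets $A_1,\ldots,A_L$ and a vector $v\in\mbb Z_q^w$, define the experiment $\Narrow(v)$ as follows. Draw uniform $B_0,\ldots,B_{h-1}\in\mbb Z_q^{w\times m}$ and put $B_h=v$. For $j\in[h]$ and $a\in\Sigma$, draw a uniform $S_{j,a}\in\{0,1\}^{w\times w}$ and a matrix $F_{j,a}$ of the size of $B_j$ with uniform integer entries in $[-2^\lambda,2^\lambda]$. Let
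\[
D_{j,a}=B_{j-1}^{-1}(S_{j,a}B_j+F_{j,a})\qquad\text{if }a\in A_{k(j)}.
\]
For all other $a$, let $D_{j,a}$ be a uniform short matrix of the same size. The output consists of $B_0$ and all $D_{j,a}$.

The lock is $\Narrow(2\Theta\mu\mathbf 1)$, carried out with trapdoors, where $\mathbf 1$ is the all-one vector. Using trapdoors changes the distribution negligibly. The same holds for all experiments below, and it is how the reductions run efficiently. The dummy lock consists of a uniform $B_0$ and uniform short matrices $D_{j,a}$.

To open the lock, multiply the matrices selected by the input. Suppose that $a_k\in A_k$ for all $k$, and drop the second index. Then
\[
B_0D_1\cdots D_h=S_1\cdots S_hv+\sum_{j=1}^hS_1\cdots S_{j-1}F_jD_{j+1}\cdots D_h.
\]
The entries of the sum are at most $h2^\lambda2^{2\lambda(h-1)}<\Theta$ in absolute value. With probability at least $7/8$, no $S_j$ has a zero row. In that case the entries of $S_1\cdots S_h\mathbf 1$ lie between $1$ and $w^h$. Since $3\Theta w^h<q/2$, the first entry of the product, reduced to $(-q/2,q/2]$, is smaller than $\Theta$ in absolute value exactly if $\mu=0$. This proves part 1).

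\subsection{Inserting a hidden program}

From now on $A_k=A_k^{b_k}$. A \textit{program} consists of a set $\Omega_0$ of size $2L\ell P$, a subset $V_0\subset\Omega_0$, and permutations $\pi_{j,\beta}$ of $\Omega_0$ for $j\in[h]$ and $\beta\in\{0,1\}$. Each layer adds two new states, which record the bit that was read:
\[
\Omega_j=\Omega_{j-1}\cup\{(j,0),(j,1)\}.
\]
The permutations fix the new states. The sets $V_j$ of states which are active on input $b$ are defined by
\[
V_j^\beta=\pi_{j,\beta}(V_{j-1})\cup\{(j,\beta)\},\qquad V_j=V_j^{b_{k(j)}}.
\]

Let $*$ be one further state, and let $H$ be a family of vectors $H^\omega\in\mbb Z_q^w$, $\omega\in\Omega_h\cup\{*\}$. The experiment $\Wide(H)$ is as follows. For $j<h$ and $\omega\in\Omega_j\cup\{*\}$, draw uniform $B_j^\omega\in\mbb Z_q^{w\times m}$, and put $B_h^\omega=H^\omega$. Draw $S_{j,a}$ and $F_{j,a}$ as before, and let
\[
Y_{j,a}^\omega=S_{j,a}B_j^\omega+E_{j,a}^\omega\qquad(\omega\in\Omega_j)
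\]
with independent $\chi_\kappa$-noise. If $a\in A_{k(j)}^\beta$, let $D_{j,a}$ be a uniform short solution of the system
\begin{align}
B_{j-1}^*D&=S_{j,a}\bigl(B_j^*+B_j^{(j,\beta)}\bigr)+F_{j,a},\label{eq:star}\\
B_{j-1}^\omega D&=Y_{j,a}^{\pi_{j,\beta}(\omega)}\qquad(\omega\in\Omega_{j-1}).\label{eq:states}
\end{align}
This is well defined because $A_k^0$ and $A_k^1$ are disjoint. If $a$ is in neither set, $D_{j,a}$ is a uniform short matrix. The output consists of $B_0^*+\sum_{\omega\in V_0}B_0^\omega$ and all $D_{j,a}$. Given the program and $H$, this experiment does not use $b$.

\begin{lem}\label{lem:insert}
Fix $b$, $v$ and a program. If the $H^\omega$, $\omega\in\Omega_h$, are independent and uniform and
\begin{equation}\label{eq:relation}
H^*+\sum_{\omega\in V_h}H^\omega=v,
\end{equation}
then $\Wide(H)\approx\Narrow(v)$.
\end{lem}

\begin{proof}
Put $B_j=B_j^*+\sum_{\omega\in V_j}B_j^\omega$. Then $B_h=v$. The matrices $B_j$ for $j<h$ and $B_j^\omega$ for $j\leq h$, $\omega\in\Omega_j$, are independent and uniform. Let $\mc H_j$ be the experiment in which layers $1,\ldots,j$ are generated as in $\Wide$ and the later layers as in $\Narrow$. It suffices to show $\mc H_j\approx\mc H_{j-1}$.

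Consider layer $j$ of $\mc H_j$ and some $a\in A_{k(j)}^\beta$. Adding to \eqref{eq:star} the equations \eqref{eq:states} with $\omega\in V_{j-1}$ does not change the set of solutions. It replaces \eqref{eq:star} by
\begin{equation}\label{eq:live}
B_{j-1}D=S_{j,a}B_j+\sum_{\omega\in V_j^\beta}Y_{j,a}^\omega-\sum_{\omega\in V_j}Y_{j,a}^\omega+F_{j,a}+E',
\end{equation}
where $E'$ is a signed sum of at most $3W$ of the noise matrices. Since $F_{j,a}$ is independent of everything else, flooding allows us to delete $E'$.

Now the matrices $B_j^\omega$, $\omega\in\Omega_j$, enter the experiment only through the $Y_{j,a}^\omega$. A reduction can generate everything else, using joint trapdoors for $(B_i,(B_i^\omega)_{\omega\in\Omega_i})$ if $i<j$ and trapdoors for $B_i$ alone if $j\leq i<h$. By Lemma \ref{lem:lwe}, part 1), we may therefore replace all $Y_{j,a}^\omega$ by independent uniform matrices. The right-hand sides of \eqref{eq:states} are then independent and uniform.

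If $\beta=b_{k(j)}$, the two sums in \eqref{eq:live} cancel. By Lemma \ref{lem:trapdoor}, part 2), $D_{j,a}$ is close to $B_{j-1}^{-1}(S_{j,a}B_j+F_{j,a})$. If $\beta\neq b_{k(j)}$, then $Y_{j,a}^{(j,\beta)}$ occurs exactly once in \eqref{eq:live} and not in \eqref{eq:states}. So the whole right-hand side is uniform, and $D_{j,a}$ is close to a uniform short matrix. Both statements hold conditionally on all the $B$-matrices, outside a negligible set of these. The result is $\mc H_{j-1}$.
\end{proof}

\subsection{Completion of the proof}

The string $b$ has too little entropy to hide $v$ in \eqref{eq:relation} directly. We therefore use a program which decrypts long strings with the key $b$.

Let $Q=2^\lambda$. For $k\in[L]$ and $\beta\in\{0,1\}$, draw uniform $\zeta_{k,\beta}\in\{0,1\}^\ell$. For $k\in[L]$ and $i\in[\ell]$, form the ciphertext $(g_{k,i},z_{k,i})$, where $g_{k,i}\in\mbb Z_Q^L$ is uniform and
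\[
z_{k,i}=\langle g_{k,i},b\rangle+e_{k,i}+\frac Q2\zeta_{k,b_k}(i),
\]
with noise as in Lemma \ref{lem:lwe}, part 2). Let $\hat g_{k,i}=\lfloor Pg_{k,i}/Q\rfloor$ entrywise, and let $u=\langle\hat g_{k,i},b\rangle\bmod P$. The rounding error is at most $LQ/P=Q/16$. Hence $z_{k,i}-uQ/P$ is within $Q/8$ of $\frac Q2\zeta_{k,b_k}(i)$ modulo $Q$.

The program has
\[
\Omega_0=[L]\times[\ell]\times\mbb Z_P\times\{0,1\},\qquad V_0=[L]\times[\ell]\times\{0\}\times\{0\}.
\]
For $j\leq L$, the permutation $\pi_{j,\beta}$ adds $\beta\hat g_{k,i}(j)$ to the third entry of the state $(k,i,u,o)$, and $\pi_{L+j,\beta}$ subtracts it. After its addition, $\pi_{L,\beta}$ also flips $o$ if $z_{k,i}-uQ/P$ is farther than $Q/4$ from every multiple of $Q$. Consequently,
\[
V_h=\bigl\{(k,i,0,\zeta_{k,b_k}(i)):k\in[L],i\in[\ell]\bigr\}\cup\bigl\{(k,b_k),(L+k,b_k):k\in[L]\bigr\}.
\]
By Lemma \ref{lem:insert}, averaged over $b$ and the ciphertexts, $\Narrow(v)\approx\Wide(H)$. We now change $\Wide(H)$ in three steps.

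\textit{Step 1.} Put $f_k(\zeta)=\sum_iH^{(k,i,0,\zeta(i))}$. This is a universal hash function from $\{0,1\}^\ell$ to $\mbb Z_q^w$. Draw uniform $u_1,\ldots,u_L\in\mbb Z_q^w$, and redefine
\begin{equation}\label{eq:program}
H^{(k,\beta)}=u_k-H^{(L+k,\beta)}-f_k(\zeta_{k,\beta}),\qquad H^*=v-\sum_ku_k.
\end{equation}
Then \eqref{eq:relation} still holds. Condition on $b$, the ciphertexts and the $\zeta_{k,b_k}$. The string $\zeta_{k,1-b_k}$ is uniform and occurs nowhere else, so leftover hashing makes $H^{(k,1-b_k)}$ nearly uniform and independent of the rest. The vector $H^{(k,b_k)}$ is uniform because of $u_k$. Thus the joint distribution of the program and $H$ has changed by at most $L2^{-\lambda}$.

\textit{Step 2.} Now $b$ occurs only in the ciphertexts. We replace them by uniform ones, using Lemma \ref{lem:lwe}, part 2). The reduction chooses all $\zeta_{k,\beta}$ and $H$ itself. From a sample $(g,z)$, it obtains $g_{k,i}$ by subtracting $\frac Q2(\zeta_{k,1}(i)-\zeta_{k,0}(i))$ from the $k$-th entry of $g$, and it sets $z_{k,i}=z+\frac Q2\zeta_{k,0}(i)$. If $z=\langle g,b\rangle+e$, this is a correctly distributed ciphertext. If $z$ is uniform, it is uniform.

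\textit{Step 3.} Now the $\zeta_{k,\beta}$ occur only in \eqref{eq:program}. By leftover hashing, all $H^{(k,\beta)}$ can be replaced by independent uniform vectors. Then the $u_k$ occur only in $H^*$, which is therefore uniform too.

The final experiment does not depend on $v$. Hence $\Narrow(v)\approx\Narrow(v')$ for a uniform $v'$. In the latter experiment, go through the layers $j=h,\ldots,1$. When layer $j$ is reached, $B_j$ is uniform and occurs only in the matrices $S_{j,a}B_j+F_{j,a}$. By flooding we may add $\chi_\kappa$-noise to these, and by Lemma \ref{lem:lwe} we may then make them uniform. By Lemma \ref{lem:trapdoor}, the $D_{j,a}$ become uniform short matrices. We arrive at the dummy lock, which completes the proof of Theorem \ref{thm:lock}.

\section{Proof of Theorem \ref{thm:seal}}\label{sect:sealproof}

\subsection{Reduction to a statement about sets}

Condition on $Z$. By Markov's inequality, except with probability $2^{-L^3}$ the conditional source satisfies
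\begin{equation}\label{eq:evasive}
\max_y\mbb P[s(X,y)\geq\theta-\gamma]\leq2^{-L^3}.
\end{equation}
Fix such a source. Write $R_u=(i_u,I_u)$ for the $u$-th sample and $R=(R_1,\ldots,R_N)$. Given $X=x$, the samples are independent with distribution $\phi_x(i,I)=J(I\vert x_i)/\nu$.

Call a distribution of $R$ \textit{good} if its positions are constant and its acceptance sets are distributed as in Theorem \ref{thm:lock}, part 2), for some choice of disjoint pairs and of the set of strings $b$.

\begin{lem}\label{lem:dense}
For all $\lambda$ beyond a bound which does not depend on the source, every set $\mc S$ with $\mbb P[R\in\mc S]\geq2^{-\lambda}$ contains the support of a good distribution.
\end{lem}

This implies the theorem. Start with the distribution of $R$, regarded as a measure. While its total mass is at least $2^{-\lambda}$, its support carries a good distribution. Subtract the largest multiple of that distribution which leaves the measure nonnegative. The support shrinks in each step, so the process ends. Thus the distribution of $R$ is a mixture of good distributions and a remainder of mass below $2^{-\lambda}$. Apply Theorem \ref{thm:lock} to each good component.

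\subsection{Proof of Lemma \ref{lem:dense}}

We first find a product distribution under which $\mc S$ is not too unlikely. From now on, all probabilities and information quantities refer to $(X,R)$ conditioned on $R\in\mc S$. This conditioning multiplies probabilities by at most $2^\lambda$.

Let $M=2\lambda N^2$. Given $(X,R)$, draw further independent samples $R_1',\ldots,R_M'$ from $\phi_X$. For large $\lambda$ we have $H(R)\leq N\log(\nu(2r+2))\leq2\lambda N$. By the chain rule, there is a $j<M$ such that $\Xi=(R_1',\ldots,R_j')$ satisfies
\[
I(R\wedge R_{j+1}'\vert\Xi)\leq\frac{H(R)}M\leq\frac1N.
\]
Let $p_u$ be the conditional distribution of $R_u$ given $(\Xi,R_{<u})$, and put
\[
\psi_u=\mbb E[\phi_X\vert\Xi,R_{<u}],\qquad\psi=\mbb E[\phi_X\vert\Xi].
\]
The latter two are conditional distributions of $R_{j+1}'$. Therefore
\begin{equation}\label{eq:pin}
\mbb E\,D(\psi_u\Vert\psi)=I(R_{<u}\wedge R_{j+1}'\vert\Xi)\leq\frac1N.
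\end{equation}
Moreover,
\begin{equation}\label{eq:tilt}
\sum_u\mbb E\,D(p_u\Vert\psi_u)
\stackrel{(a)}\leq\sum_u\mbb E\,D(P_{R_u\vert X,R_{<u}}\Vert\phi_X)
=\mbb E\,D(P_{R\vert X}\Vert\phi_X^{\otimes N})
\stackrel{(b)}\leq\lambda.
\end{equation}
Here $(a)$ uses the joint convexity of divergence and the independence of $\Xi$ and $R$ given $X$. Step $(b)$ holds because the divergence of the conditioned distribution of $(X,R)$ from the original one is at most $\lambda$.

Both $\psi_u$ and $\psi$ are mixtures of the $\phi_x$, so $\lvert\log(\psi_u/\psi)\rvert\leq\log3<2$. It follows that
\[
D(p_u\Vert\psi)=D(p_u\Vert\psi_u)+\sum p_u\log\frac{\psi_u}\psi
\leq D(p_u\Vert\psi_u)+D(\psi_u\Vert\psi)+2\lVert p_u-\psi_u\rVert_1.
\]
Sum over $u$, and use \eqref{eq:pin}, \eqref{eq:tilt} and the inequalities of Pinsker and Cauchy--Schwarz. This gives
\[
\mbb E\,D(P_{R\vert\Xi}\Vert\psi^{\otimes N})\leq\lambda+1+2\sqrt{2N\lambda}\leq\frac L{16}
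\]
for large $\lambda$, since $L\geq\lambda^2$ and $t=O(\log\lambda)$. As $P_{R\vert\Xi}$ is supported on $\mc S$, the divergence is at least $-\log\psi^{\otimes N}(\mc S)$. Hence, with probability at least $1/2$ over $\Xi$,
\begin{equation}\label{eq:large}
\psi^{\otimes N}(\mc S)\geq2^{-L/8}.
\end{equation}

Next we show that $\Xi$ does not help to approximate $X$. Let $y(\Xi)$ maximize $\mbb E[s(X,y)\vert\Xi]$. The maximum is
\[
v(\Xi)=\frac1\nu\sum_{i=1}^\nu\max_{y\in\mc Y}\mbb E[s(X_i,y)\vert\Xi].
\]
The positions in $\Xi$ are independent of $X$. Once they are fixed, $y(\Xi)$ takes at most $(2r+2)^M$ values. By \eqref{eq:evasive},
\[
\mbb P[s(X,y(\Xi))\geq\theta-\gamma]\leq(2r+2)^M2^{\lambda-L^3},
\]
which tends to zero because $M=o(L^3)$. Scores are at most 1, and \eqref{eq:evasive} implies $\theta>\gamma$. So whenever $v(\Xi)>\theta-\gamma/2$, this event has conditional probability at least $\gamma/2$. For large $\lambda$ we can therefore fix a value of $\Xi$ for which \eqref{eq:large} holds and $v(\Xi)\leq\theta-\gamma/2$.

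Finally we construct the decoys. For each position $i$, apply Lemma \ref{lem:pairing} to the posterior distribution of $X_i$ given this value of $\Xi$. Draw $N$ independent triples $(i_u,I_u^0,I_u^1)$, with $i_u$ uniform and the half-lines drawn from the pairing for $i_u$. Each pair intersects with probability $2\delta v(\Xi)$. Draw a uniform $b\in\{0,1\}^L$, and in block $k$ select the samples $(i_u,I_u^{b_k})$. Since the pairings are symmetric, the selected sequence has distribution $\psi^{\otimes N}$.

By \eqref{eq:large} and Lemma \ref{lem:blocks}, with probability at least $2^{-L/8}-2^{-L}\geq2^{-L/4}$ this sequence lies in $\mc S$ and at least $L/2$ blocks have disjoint acceptance sets. Fix the triples, and the bits $b_k$ of the other blocks, so that the conditional probability of this event is at least $2^{-L/4}$. At least $L/2$ bits remain free, so at least $2^{L/4}$ strings $b$ select a sequence in $\mc S$. A uniform choice among them gives a good distribution. This proves the lemma.

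\section{Proofs for Section \ref{sect:asymptotics}}\label{sect:codingproofs}

\subsection{Proof of Theorem \ref{thm:arbitrary}}

\paragraph{The code}
Take an efficient enumeration $(s_j,\gamma_j)$ of all pairs of a rational score function and a positive rational number. Let $\tau_j$ be the test with threshold $\theta_j=\mbb E_{P_T}s_j-2\gamma_j$ and $\delta=1/(2r+2)$. Put $\eta=\lfloor\nu^{\alpha/8}\rfloor$. Call $j$ \textit{active} if $j\leq\eta$ and $\tau_j$ admits a seal of cost at most $\eta$. Every fixed $j$ is eventually active.

The sender transmits the probe $X$. For each active $j$, she draws a uniform $K_j\in\{0,1\}^\eta$ and seals it under $X$ with the test $\tau_j$. She stretches $K=\bigoplus_jK_j$ by a pseudorandom generator and adds the result to the message. The seals and the masked message are sent with the given code of length $n$. The seals occupy at most $\eta^4=o(n)$ bits and $\nu=o(n)$, so no rate is lost.

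Let $Y$ be the received probe. For each active $j$, Hoeffding's inequality gives $s_j(X,Y)\geq\theta_j+\gamma_j$ except with probability $e^{-2\nu/\eta}$. The error probability therefore exceeds that of the given code by at most $\eta(e^{-2\nu/\eta}+\eta e^{-\eta/8})$.

\paragraph{Decomposition of the posterior}
Consider an eavesdropper who cannot imitate $T$. The test which she fails may depend on $Z$ and on $X$, so we split her posterior into pieces. Fix a rational $0<\epsilon\leq\epsilon_0/7$. Choose a finite set $\mc J$ of indices with $\gamma_j=\epsilon$ whose score functions are $\epsilon$-dense in $[0,1]^{\mc X\times\mc Y}$ in the maximum norm.

Condition on $Z=z$. Call a set $\mc F\subset\mc X^\nu$ of positive probability \textit{hard for $j$} if
\[
\max_y\mbb P[s_j(X,y)\geq\theta_j-\epsilon\mid X\in\mc F,Z=z]\leq2^{-3\eta^4}.
\]
Successively remove sets which are hard for some $j\in\mc J$, until the remainder $\mc F_z$ contains no such set. We claim that $\mbb P[X\in\mc F_Z]$ is negligible.

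Go through the indices $j\in\mc J$, starting with the set $\mc F_z$. The current set is not hard for $j$. So there is a string $y^j$ which reaches the score $\theta_j-\epsilon$ on a fraction at least $2^{-3\eta^4}$ of its probability, and we pass to that subset. For every $x$ in the final set, the joint types $P_j$ of $(x,y^j)$ satisfy
\[
\langle s_j,P_j-P_T\rangle\geq-3\epsilon\qquad(j\in\mc J).
\]
Hence $\max_j\langle s,P_j-P_T\rangle\geq-5\epsilon$ for every $s\in[0,1]^{\mc X\times\mc Y}$. By the minimax theorem, some convex combination of the $P_j$ is within $5\epsilon$ of $P_T$.

The strings $y^j$ depend only on $z$. Let the eavesdropper draw weights uniformly from the simplex on $\mc J$, and copy each letter independently from one of the $y^j$ according to these weights. With a positive probability independent of $x$ and $\nu$, her weights are within $\epsilon$ of the right ones. By Hoeffding's inequality, her joint type with $x$ is then within $7\epsilon$ of $P_T$ with probability tending to one. A deterministic strategy does at least as well. Thus, for some constant $c_0>0$ and all large $\nu$,
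\[
c_0\,2^{-3\lvert\mc J\rvert\eta^4}\,\mbb P[X\in\mc F_Z]\leq2^{-\nu^\alpha}.
\]
Since $\eta^4\leq\nu^{\alpha/2}$, the claim follows.

\paragraph{Security}
Condition on $z$ and on $X$ lying in one of the removed sets, which is hard for $j$, say. Reveal the keys and random choices of all other tests, and the letters which they read. These letters take at most $2^{\eta^4}$ values, so $G_{\tau_j}$ is at most $2^{-2\eta^4}$. By Corollary \ref{cor:key}, the seals of $K_j$ can be replaced by dummy seals. Then $K$ is uniform and independent of $Z$ and all seals, so the mask can be replaced by a uniform string. The view no longer depends on the message. Since $\mc J$ is finite and fixed, the bounds are uniform over the pieces. This completes the proof.

\subsection{Proof of Theorem \ref{thm:quantum}}

\paragraph{Part 1)}
Take a measurement of the output of $T^{\otimes k}$ which the eavesdropper cannot reproduce, with outcome set $\mc Y$. Let $\mc X$ be a finite set of input states which spans all operators on the $k$ inputs. This gives a discrete channel $T':\mc X\to\mc Y$. Put $\rho_x=U^{\otimes k}(x)/\lvert\mc X\rvert$, restricted to the support of $\bar\rho=\sum_x\rho_x$.

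The channels from $\mc X$ to $\mc Y$ which the eavesdropper obtains by measurements form a compact convex set. By linearity, it does not contain $T'$. Hence there is a rational score function for which
\[
\mbb E_{P_{T'}}s>\max_{(M_y)}\sum_y\tr(M_y\sigma_y)=\min\{\tr\Lambda:\Lambda\geq\sigma_y\text{ for all }y\},
\]
where $(M_y)$ ranges over measurements and the equality is semidefinite duality \cite{YKL}. Take a minimizer $\Lambda$. Choose $\theta$ and $\gamma$ with $\mbb E_{P_{T'}}s\geq\theta+\gamma$ and $\tr\Lambda\leq\theta-\gamma$. Since $\bar\rho$ is invertible, Lemma \ref{lem:pairing} applies for sufficiently small $\delta$.

To transport one bit, the sender transmits $N$ fresh uniform letters $x_u\in\mc X$, draws $I_u$ from $J(\cdot\vert x_u)$, and locks the bit with the acceptance sets. By \eqref{eq:hit}, Lemma \ref{lem:blocks} and Theorem \ref{thm:lock}, the receiver obtains it with probability at least $3/4$.

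The joint state of the half-lines and the eavesdropper's systems can also be generated as follows. For each $u$, draw $(I_u^0,I_u^1)$ with probability $\tr\rho(I_u^0,I_u^1)$, and give her the normalized state $\rho(I_u^0,I_u^1)$. Then draw a uniform $b\in\{0,1\}^L$ and use the half-lines $I_u^{b_i}$ in block $i$. Each pair intersects with probability $2\delta\tr\Lambda$, so Lemma \ref{lem:blocks} applies. Condition on all pairs and on the bits of the blocks whose acceptance sets intersect. Except with probability $2^{-L}$, at least $L/2$ bits remain uniform. Her state is now a fixed product state, which a circuit can prepare without knowing $b$. By Theorem \ref{thm:lock}, the lock can be replaced by a dummy lock.

Let $\eta=\lfloor n^{1/4}\rfloor$, and take $\lambda$ maximal such that $N$ and the length of a lock are at most $\eta$. Transport each bit of an $\eta$-bit key $\eta$ times, and mask the message as before. The overhead is $O(\eta^3)=o(n)$. It remains to send the locks and the masked message reliably. By the definition of $C(T)$, fixed block encodings and measurements give discrete channels whose capacity per use of $T$ is arbitrarily close to $C(T)$, and we use a code for such a channel. The eavesdropper's outputs for this part can be prepared efficiently from the classical codeword. Replacing the locks one at a time, and then the mask, proves security.

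\paragraph{Part 2)}
It suffices to show that if $U$ mimics $T$, then $T$ is a degraded version of $U$. For classical output, this is the case $k=1$ of the definition.

Let the Choi state be distillable, let $d$ be the output dimension of $T$, and let $\epsilon>0$. A distillation protocol has Kraus operators of product form, and one of them attains at least the average fidelity. Absorb its first factor into the input state. This gives a state $\psi$ of a $d$-dimensional reference system and $k$ inputs, and a filter on the $k$ outputs which succeeds with positive probability. Upon success, the reference and the filter output are within $\epsilon$ of a maximally entangled state in trace distance.

Send so many copies of $\psi$ through $T$ that some filter succeeds with probability at least $1-\epsilon$. Send one more system through $T$, in an arbitrary state $\rho$. The receiver applies the filters and selects the first success. He then makes a Bell measurement on that filter output and on $T(\rho)$. Applying the teleportation correction to the corresponding reference produces a state within $2\epsilon$ of $T(\rho)$. If all filters fail, a fixed state is produced.

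The receiver's actions form a single measurement. Replace $T$ by $U$, and this measurement by the one which mimics it. Both induce the same measurement on the channel inputs, so the joint state of the outcome and the references is unchanged. Preparing the copies of $\psi$, applying $U$ to them, measuring and correcting now constitute a quantum channel $\mc D_\epsilon$ which acts on $U(\rho)$. Thus $\mc D_\epsilon(U(\rho))$ is within $2\epsilon$ of $T(\rho)$ for every $\rho$. By compactness, a limit point $\mc D$ satisfies $\mc D\circ U=T$.

\section{Conclusion}\label{sect:conclusion}

\subsection{Summary}

Under LWE, one modular code reaches the capacity of the main channel and is semantically secure against every efficient eavesdropper who cannot imitate that channel. The same security component is a fuzzy extractor for all sources with enough fuzzy min-entropy. For quantum channels with a distillable Choi state, degradedness is the only obstacle to secure communication.

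\subsection{Practical aspects and open questions}

The results are asymptotic and conditional. Some computational hardness is unavoidable, since the codes work for pairs where information-theoretic security is impossible \cite{CK}. A lock has size $\lambda^{O(1/(\delta\gamma)^2)}$, so the construction is far from practical. We do not know whether the size can be made polynomial in $1/\gamma$, or whether a polynomial LWE modulus suffices.

Arbitrary memory is treated only for classical observations, and only on the probe. An unrestricted channel acting on the locks could itself break LWE. For quantum channels whose Choi state is not distillable, part 1) of Theorem \ref{thm:quantum} gives a sufficient condition which we have not shown to be necessary.

\appendix[Proofs of Lemmas \ref{lem:lwe} and \ref{lem:trapdoor}]

\begin{proof}[Proof of Lemma \ref{lem:lwe}]
1) It suffices to treat one column of $B$. Given a challenge $(A,y)$, let $S$ consist of the binary digits of the entries of $A$. Then $S$ is uniform and $A=SG$ for a fixed matrix $G$. Output $(S,y+Ss')$ with a uniform $s'$. If $y=As+e$, the second component is $S(Gs+s')+e$, and $Gs+s'$ is uniform. If $y$ is uniform, so is the second component.

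2) Apply Assumption \ref{ass:lwe} with $\kappa=\lambda$ to each column of $A$. For every fixed $b$, this lets us replace $A$ by $A'C+E$, where $A'$ and $C\in\mbb Z_Q^{\lambda^c\times L}$ are uniform and $E$ is $\chi_\lambda$-noise. The second component becomes $A'Cb+Eb+e$. By flooding, replace $Eb$ by fresh $\chi_\lambda$-noise $e'$. Since $L/4\geq\lambda^{c+1}+2\lambda$, leftover hashing replaces $Cb$ by an independent uniform $s$. By Assumption \ref{ass:lwe}, replace $A's+e'$ by a uniform vector. Finally, replace $A'C+E$ by a uniform matrix again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trapdoor}]
Let $G$ be the $R\times R\kappa$ matrix with $G\,\mathrm{bits}(v)=v$ for all $v\in\mbb Z_q^R$. Draw a uniform $A\in\mbb Z_q^{R\times(m-R\kappa)}$ and a uniform binary matrix $C$ with $R\kappa$ columns, and set $B=(A\mid G-AC)$. By leftover hashing, $B$ is within $m2^{-\lambda}$ of uniform. The vector
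\[
f(v)=\begin{pmatrix}C\,\mathrm{bits}(v)\\ \mathrm{bits}(v)\end{pmatrix}
\]
has entries in $[0,m]$ and satisfies $Bf(v)=v$.

Given $u$, draw a uniform integer vector $p\in[-\Delta-m,\Delta]^m$ and output $d=p+f(u-Bp)$. Then $Bd=u$. A short solution $d_0$ is produced by exactly the $q^R$ vectors $p=d_0-f(v)$. So every short solution has probability $q^R/(2\Delta+m+1)^m$, whatever $u$ is. The output is short whenever $p\in[-\Delta,\Delta-m]^m$, which has probability at least $1-m^2/\Delta=1-2^{-\lambda}$. This proves 1).

It also shows that the numbers of short solutions for any two right-hand sides have ratio at least $1-2^{-\lambda}$. This holds for every generated $B$, hence for all but a fraction $m2^{-\lambda}$ of all $B$. For such a matrix, let $d=(B')^{-1}(u')$. Then $B''d$ is within $2^{-\lambda}$ of uniform, and given $B''d=u''$ the vector $d$ is distributed as $B^{-1}(u',u'')$. This proves 2).
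\end{proof}

\end{document}
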